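\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Spectral projections on semisimple symmetric spaces]{The $L^2$-range of the generalized spectral projections on semisimple symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

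\begin{abstract}
We prove Strichartz's characterization of $L^2$, by the mean-square growth of the generalized spectral projections, on every symmetric space $G/H$ of a connected linear semisimple group. The subgroup $H$ may be noncompact, and all series of the Plancherel formula are included. We also determine the $L^2$-range of the corresponding Poisson transforms. The main step is a restriction theorem whose constant depends neither on the $K$-type nor on the spectral parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected linear semisimple Lie group, $\sigma$ an involution of $G$, and $H$ an open subgroup of $G^\sigma$. The algebra $\mathbb D(Z)$ of invariant differential operators on $Z=G/H$ is commutative. Its spectral resolution writes each $f\in L^2(Z)$ as a superposition of joint eigenfunctions,
$$f=\int \cQ_\zeta f\,d\zeta .$$
The parameter $\zeta$ runs over countably many flat pieces of various dimensions $d(\zeta)$, and $d\zeta$ is Lebesgue measure on each piece. The pieces of dimension zero give the discrete series.

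Strichartz \cite{St} proposed to describe the eigenfunctions $\cQ_\zeta f$ by their mean-square growth on large balls $B(R)$, as Agmon and H\"ormander \cite{AH} had done for operators with constant coefficients. On real hyperbolic space his formula reads
$$\|f\|^2=\pi\lim_{R\to\infty}\int_0^\infty\frac1R\int_{B(R)}|\cQ_\lambda f|^2\,dx\,d\lambda .$$
For Riemannian spaces $G/K$ of noncompact type, he conjectured that the finiteness of such averages characterizes both the Poisson transforms of $L^2$ boundary data and the spectral decompositions of $L^2$ functions \cite[Conjectures 4.5, 4.6]{St}.

For scalar functions on $G/K$ this was settled by Kaizuka \cite{Ka}, after work in rank one by Ionescu \cite{Io} and others. Boussejra and Koufany proved it for differential forms \cite{BK1} and spinors \cite{BK2} on real hyperbolic space. Some other bundles are treated in \cite{BIO,BO}. For a group, the question is close to the asymptotic Schur orthogonality of Kazhdan and Yom Din \cite{KY}, proved for $K$-finite vectors of real groups in \cite{AL} and for all vectors of the boundary representation in \cite{BBP}. For general $G/H$, truncated inner products of $K$-finite Eisenstein integrals were computed by Delorme \cite{De1}. Characterizing $L^2$ requires in addition a bound that is uniform over all $K$-types and all series. We know of no earlier bound of this kind on $G/H$.

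Our main result, Theorem \ref{mainQ}, establishes the statement conjectured by Strichartz on every $Z=G/H$. Put
$$c_d=(2\pi)^{-d}\operatorname{vol}\{X\in\R^d:|X|<1\},\qquad\text{so that } c_0=1,\ c_1=1/\pi .$$
We prove that for all $f\in L^2(Z)$,
\begin{equation}\label{intro}
\|f\|^2=\lim_{R\to\infty}\int\frac{1}{c_{d(\zeta)}R^{d(\zeta)}}\int_{B(R)}|\cQ_\zeta f|^2\,dx\,d\zeta ,
\end{equation}
and that the supremum over $R\ge1$ is at most $C\|f\|^2$. Conversely, every measurable family of joint eigenfunctions for which these averages stay bounded comes from a unique $f\in L^2(Z)$. This is a Plancherel theorem stated entirely in terms of eigenfunctions and their growth. The corresponding result for a single $\zeta$, Theorem \ref{mainP}, describes the $L^2$-range of the Poisson transforms. The case of a group manifold already covers every homogeneous vector bundle over every $G/K$ (Remark \ref{special}).

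The method of \cite{Ka,BK1} uses the compact support of the Radon transform and asymptotic expansions of spherical functions. For noncompact $H$, the Radon transform does not preserve compactness of supports, and the constants in the expansions depend on the $K$-type. We argue differently. On the real line, multiplying the kernel of the translation by $X$ by $\cosh(x-y)$ multiplies that operator by $\cosh X$. On the other hand, $\cosh(x-y)$ is a sum of two products, of size at most $e^{2R}$ when $|x|,|y|\le R$. Comparing these facts shows that the operator is small on $L^2(-R,R)$ when $|X|$ is much larger than $2R$.

On $Z$ we replace $\cosh$ by spherical polynomials. They act on spectral multipliers by difference operators, described by Cherednik \cite{Ch} through the degenerate double affine Hecke algebra. Our key lemma (Lemma \ref{key}) extracts pure translations from these operators by a Noetherian argument. Only finitely many rational functions appear in it, and this is the source of the uniformity. The proofs of the main theorems use the Plancherel theorem only to locate the spectrum (Theorem \ref{spec}).

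The paper is organized as follows. Section 2 fixes notation. Section 3 proves the restriction theorem, and Section 4 introduces the eigenspaces and Poisson transforms. The main theorems are stated in Section 5. Section 6 gives a mean value formula, and the proofs are completed in Sections 7--9. Two algebraic lemmas are proved in the appendix.

\section{Notations and Preliminaries}

\subsection{Invariant operators and spherical polynomials}
General references are \cite{HS,He}. Fix a Cartan involution $\theta$ commuting with $\sigma$. Let $K=G^\theta$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p=\mathfrak h\oplus\mathfrak q$ be the eigenspace decompositions. All norms come from the Killing form.

Each $x\in Z$ has the form $k\exp(Y)H$ with $k\in K$ and $Y\in\mathfrak p\cap\mathfrak q$. Put $|x|=|Y|$ and $B(R)=\{x:|x|<R\}$. Since $|gH|$ is the distance in $G/K$ from $g^{-1}K$ to the $H$-orbit of the origin,
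\begin{equation}\label{lip}
\bigl|\,|\exp(Y)x|-|x|\,\bigr|\le|Y|\qquad(Y\in\mathfrak g).
\end{equation}
We write $(f,g)=\int_Zf\bar g\,dx$ for an invariant measure $dx$, and $L^2_c$ for the compactly supported elements of $L^2(Z)$.

Let $\mathfrak a_{\mathfrak q}$ be maximal abelian in $\mathfrak p\cap\mathfrak q$, and let $\mathfrak b\supset\mathfrak a_{\mathfrak q}$ be a $\theta$-stable Cartan subspace of $\mathfrak q$. Let $\Sigma$ consist of \emph{twice} the roots of $\mathfrak b_\C$ in $\mathfrak g_\C$. This root system may be nonreduced. Let $k_\alpha$ be half the multiplicity of $\alpha/2$, choose positive roots, and put $\rho=\frac12\sum_{\alpha>0}k_\alpha\alpha$. Denote by $V$ the real span of $\Sigma$, by $W$ the Weyl group, by $Q=\mathbb Z\Sigma$ the root lattice, and by $Q^+$ its dominant part. The inner product $\la\,,\ra$ of $V$ is extended bilinearly to $V_\C$. We identify $\mathfrak a_{\mathfrak q}^*$ with the fixed space of $-\theta$ in $V$. For a function $m$ on $V_\C$, let $m^\natural$ be its average over $W$.

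For $\kappa\in Q^+$, the finite-dimensional module of highest weight $\kappa$ and its dual have $H$-fixed vectors $v,v^*$ with $v^*(v)=1$. This is the Cartan--Helgason theorem. It holds for disconnected $H$ too: the components of the fixed group of $\sigma$ in the complex adjoint group are represented by elements of $\exp\mathfrak b_\C$ with square one \cite{KR}, and these are annihilated by $Q$.

Put $\varphi_\kappa(gH)=v^*(gv)$. Restricted to $\exp\mathfrak b$, this function belongs to $\C[Q]^W$, has its exponents in $\conv(W\kappa)$, and contains $e^\kappa$ with nonzero coefficient. Expanding in a basis gives a finite sum
\begin{equation}\label{sep}
\varphi_\kappa(x^{-1}y)=\sum_i a_i(y)\overline{b_i(x)},\qquad |a_i(x)|+|b_i(x)|\le C_\kappa e^{|\kappa||x|},
\end{equation}
where the $a_i$, and likewise the $b_i$, span a finite-dimensional $G$-module of functions on $Z$.

We write the Harish-Chandra isomorphism from $W$-invariant polynomials on $V_\C$ onto $\mathbb D(Z)$ as $p\mapsto D_p$, normalized by $D_p\varphi_\kappa=p(\kappa+\rho)\varphi_\kappa$. The Casimir operator $\Box$ corresponds to $\la\zeta,\zeta\ra-|\rho|^2$.

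\subsection{The joint spectrum}
Formally self-adjoint elements of $\mathbb D(Z)$ are essentially self-adjoint on $C_c^\infty(Z)$ \cite{vdB}. By Nelson's commutation theorem \cite{Ne}, $\mathbb D(Z)$ therefore has a joint spectral measure $E$ on $V_\C/W$, commuting with $G$.

Let $\cU$ be the smallest family of subspaces of $V$ that contains the $W$-conjugates of $\mathfrak a^*_{\mathfrak q}$ and is closed under mutual intersections and intersections with root hyperplanes. It is finite, and its members are rational with respect to $Q$. Given a lattice $\Gamma=N_0^{-1}Q$, call
$$\Pi=\Lambda+iU,\qquad U\in\cU,\quad\Lambda\in\Gamma\cap U^\perp,$$
a \emph{plane}, and let $S$ be the union of all planes.

\begin{theorem}[\cite{De2,BS,OM}]\label{spec}
For some integer $N_0\ge1$, the measure $E$ is carried by $S/W$. If $f\in L^2(Z)$ is $K$-finite, then $(E(\cdot)f,f)$ is carried by the image of finitely many planes.
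\end{theorem}

Indeed, by the Plancherel theorem of Delorme and of van den Ban and Schlichtkrull, the parameters that occur are $\Lambda+i\lambda$, where $\lambda\in\mathfrak a_{P\mathfrak q}^*$ for a $\sigma\theta$-stable parabolic subgroup $P=M_PA_PN_P$, and $\Lambda\perp\mathfrak a_{P\mathfrak q}^*$ is a discrete series parameter of one of finitely many symmetric spaces of $M_P$. By Oshima and Matsuki, these $\Lambda$ lie in a rational lattice, and finitely many occur with a given $K$-type; see also \cite[Theorem 1.1]{KKOS}.

Fix such a $\Gamma$. Let $U^\circ$ be $U$ with all smaller members of $\cU$ removed, and put $\Pi^\circ=\Lambda+iU^\circ$. If $U^\circ$ meets $U'\in\cU$, then $U\subset U'$. The \emph{strata} $\Pi^\circ$ partition $S$, and we put $d(\zeta)=\dim U$ on $\Pi^\circ$. An element of $W$ fixing a point of $\Pi^\circ$ fixes all of $\Pi$. So $\Pi^\circ\to S/W$ is locally injective, and we give its image the measure $d\zeta$ that is locally Lebesgue measure on $U$. When $U=0$, this is counting measure.

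For $f,g\in L^2(Z)$, define a $W$-invariant complex measure $t_{f,g}$ on $S$ by
$$\int m\,dt_{f,g}=\int m^\natural\,d(Ef,g).$$
Its total variation is at most $\|f\|\|g\|$. Let $\zeta_0\in\Pi^\circ$ and $w=|W\zeta_0|$. A small neighbourhood $\Omega$ of $\zeta_0$ in $\Pi^\circ$ has $w$ disjoint $W$-translates, so $t_{g,g}(\Omega)\le\|g\|^2/w$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{CS}
\Bigl|\int m\,dt_{f,g}\Bigr|\le\|g\|\Bigl(w^{-1/2}\|m\|_{L^2(\Omega,t_{f,f})}+\|m\|_{L^2(S\setminus\Omega,t_{f,f})}\Bigr).
\end{equation}

We shall isolate a plane $\Pi=\Lambda+iU$ with the following Gaussians. Write $\zeta=\zeta_U+\zeta_\perp$ according to $V=U\oplus U^\perp$, and put
$$\Theta_N(\zeta)=\exp\bigl(N\la\zeta_\perp,\zeta_\perp\ra-N|\Lambda|^2\bigr).$$
If $\Pi'=\Lambda'+iU'$ is a plane with $U\subset U'$ and $\Lambda-\Lambda'\in U'$, then
\begin{equation}\label{peak}
\Theta_N(\Lambda'+i\lambda)=\exp\bigl(-N|\Lambda-\Lambda'|^2-N|\lambda_\perp|^2\bigr)\qquad(\lambda\in U').
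\end{equation}
On such a plane, $\Theta_N$ decreases to the indicator function of $\Pi$ as $N\to\infty$.

\section{The restriction theorem}

\begin{theorem}[Restriction theorem]\label{restr}
For $f,g\in L^2_c$, the measure $t_{f,g}$ has a real analytic density $\tau_{f,g}$ with respect to Lebesgue measure on each stratum. There is a constant $C$, depending only on $Z$ and $\Gamma$, such that
$$|\tau_{f,g}(\zeta)|\le CR^{d(\zeta)}\|f\|\|g\|$$
for all $\zeta\in S$, $R\ge1$ and $f,g\in L^2(B(R))$.
\end{theorem}

We need two algebraic lemmas, whose proofs are given in the appendix.

\begin{lemma}\label{pieri}
For each $\kappa\in Q^+$ there is a linear operator $L_\kappa$ on $W$-invariant entire functions that preserves polynomials and satisfies
\begin{gather}
|L_\kappa m(\zeta)|\le C_\kappa\sup_{|z-\zeta|\le C_\kappa}|m(z)|,\label{Lbound}\\
D_{L_\kappa p}f=\sum_i\overline{b_i}\,D_p(a_if)\label{Lpoly}
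\end{gather}
for invariant polynomials $p$ and $f\in C^\infty(Z)$. Here $a_i,b_i$ are as in \eqref{sep}.
\end{lemma}

For $\mu\in Q\setminus\{0\}$, let $\cO_\mu$ be the unital algebra generated by the functions
$$(\la\alpha,\zeta\ra+\gamma)^{-1},\qquad\alpha\in\Sigma,\quad\la\alpha,\mu\ra\ne0,\quad\gamma\in\R .$$

\begin{lemma}[Key lemma]\label{key}
Let $\mu\in Q\setminus\{0\}$. There are finitely many pairs $(j,\kappa)$, with $j\ge1$ an integer, $\kappa\in Q^+$ and $|\kappa|\le j|\mu|$, and elements $r_{j\kappa}\in\cO_\mu$, such that
$$m^\natural=\sum_{j,\kappa}L_\kappa\bigl[\bigl(r_{j\kappa}\,m(\cdot-j\mu)\bigr)^\natural\bigr]$$
whenever $m$ and all the functions $r_{j\kappa}\,m(\cdot-j\mu)$ are entire.
\end{lemma}

We first extend \eqref{Lpoly} beyond polynomials. Let $\mathcal G$ be the space of entire functions on $V_\C$ that decrease rapidly on every strip $|\operatorname{Re}\zeta|\le a$. Put $t^\kappa_{f,g}=\sum_it_{a_if,\,b_ig}$. By \eqref{sep}, its total variation satisfies
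\begin{equation}\label{var}
\|t^\kappa_{f,g}\|\le C_\kappa e^{|\kappa|(R+R')}\|f\|\|g\|\qquad\bigl(f\in L^2(B(R)),\ g\in L^2(B(R'))\bigr).
\end{equation}

\begin{lemma}\label{entire}
If $f,g\in L^2_c$ are $K$-finite and $m\in\mathcal G$ is $W$-invariant, then
\begin{equation}\label{Lmeas}
\int L_\kappa m\,dt_{f,g}=\int m\,dt^\kappa_{f,g}.
\end{equation}
\end{lemma}

\begin{proof}
Fix the $K$-types of $f$ and $g$. By Theorem \ref{spec}, all the measures lie in a fixed strip, on which $m$ and $L_\kappa m$ are bounded. Both sides are thus continuous for $f,g$ in $L^2(Z,e^{2|\kappa||x|}dx)$. By \eqref{lip}, $G$ acts continuously on this space. Analytic vectors are dense \cite{Ne}, so we may instead assume that $f$ is an analytic vector of this space and that $g\in C_c^\infty(Z)$.

Then $h=f$ and $h=a_if$ are analytic vectors of $L^2(Z)$, and so $\|\Box^nh\|\le C^{n+1}(2n)!$. On the strip, $|\zeta|^2\le|\la\zeta,\zeta\ra|+C$. Hence $e^{c|\zeta|}$ is integrable for all our measures, for some $c>0$.

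By \eqref{Lpoly}, the identity \eqref{Lmeas} holds for polynomials. Summing the Taylor series and using \eqref{Lbound}, we obtain it for $e_X=(e^{\la\cdot,X\ra})^\natural$ with $X\in V_\C$ small. Both sides are holomorphic in the tube $|\operatorname{Im}X|<c$, so it holds for all $X\in V$. Finally, $m=\int_V\psi(X)e_X\,dX$ with $\psi$ decreasing faster than any exponential. Integrating in $X$ proves the lemma.
\end{proof}

Fix $U\in\cU$ of dimension $d\ge1$. For each $U'\in\cU$ not containing $U$, choose a real linear form $\ell$ on $V$ that is integral on $\Gamma$, zero on $U'$ and nonzero on $U$. Let $\mathcal L$ be the resulting finite list. It can be chosen so that no $\ell\in\mathcal L$ vanishes at a prescribed point of $U^\circ$.

\begin{proposition}\label{huygens}
Given $U$, $\mathcal L$ and $0<\varepsilon<1$, there are constants $C,\delta>0$, finitely many roots $\alpha_i\not\perp U$, and real numbers $\gamma_i$ with the following property. For any plane $\Pi=\Lambda+iU$ and any $\zeta_0=\Lambda+i\lambda_0\in\Pi$, put
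\begin{equation}\label{defn}
n(\zeta)=e^{\la\zeta_U-i\lambda_0,\,\zeta_U-i\lambda_0\ra}\prod_{\ell\in\mathcal L}\frac{\sin2\pi\ell(\zeta)}{\cosh2\pi\ell(\lambda_0)}\prod_i\frac{\la\alpha_i,\zeta\ra+\gamma_i}{1+|\la\alpha_i,\zeta_0\ra|}.
\end{equation}
Then for all $f\in L^2(B(R))$, $g\in L^2(B(R'))$ and $X\in U$,
$$\Bigl|\int_\Pi e^{\la\zeta,X\ra}n\,dt_{f,g}\Bigr|\le C\|f\|\|g\|\min\bigl(1,e^{\delta(R+R'-(1-\varepsilon)|X|)}\bigr).$$
\end{proposition}

\begin{proof}
By density we may assume $f$ and $g$ are $K$-finite. Choose finitely many nonzero $\mu\in U\cap Q$ such that every $X\in U$ satisfies
\begin{equation}\label{direction}
\la\mu,X\ra\ge(1-\varepsilon)|\mu||X|
\end{equation}
for one of them, and let $\delta$ be the least of their lengths. Apply Lemma \ref{key} to each $\mu$. Choose $q=\prod_i(\la\alpha_i,\cdot\ra+\gamma_i)$ so as to clear all denominators, in the sense that each $r_{j\kappa}\,q(\cdot-j\mu)$ is a linear combination of subproducts of $q(\cdot-j\mu)$. Then, for $\zeta=\Lambda+i\lambda\in\Pi$,
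\begin{equation}\label{nbound}
|n(\zeta)|+|r_{j\kappa}(\zeta)n(\zeta-j\mu)|\le Ce^{-|\lambda-\lambda_0|^2+C|\lambda-\lambda_0|}\le C',
\end{equation}
with constants independent of $\Lambda$ and $\lambda_0$. Since $\Lambda\perp X$, this proves the bound $C\|f\|\|g\|$.

Now suppose $R+R'<(1-\varepsilon)|X|$, and choose $\mu$ as in \eqref{direction}. The measures $t_{f,g}$ and $t^\kappa_{f,g}$ are carried by finitely many planes $\Pi'=\Lambda'+iU'$. Choose a polynomial $p$ in $\zeta_\perp$, with $p(\Lambda)=1$, that vanishes on those $\Pi'$ with $U\subset U'$ and $\Lambda-\Lambda'\notin U'$. The function $m=e^{\la\cdot,X\ra}np\,\Theta_N$ lies in $\mathcal G$, and so do the functions $r_{j\kappa}m(\cdot-j\mu)$. Translation by $\mu$ does not change $p$ or $\Theta_N$. Lemmas \ref{key} and \ref{entire} give
$$\int e^{\la\zeta,X\ra}np\,\Theta_N\,dt_{f,g}=\sum_{j,\kappa}e^{-j\la\mu,X\ra}\int e^{\la\zeta,X\ra}r_{j\kappa}\,n(\cdot-j\mu)\,p\,\Theta_N\,dt^\kappa_{f,g}.$$
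On a plane with $U\not\subset U'$, all integrands vanish, because the sine factors are $\Gamma$-periodic and one of them vanishes on $\Pi'$. On the other planes, either $p$ vanishes or \eqref{peak} applies. Letting $N\to\infty$, we obtain
$$\int_\Pi e^{\la\zeta,X\ra}n\,dt_{f,g}=\sum_{j,\kappa}e^{-j\la\mu,X\ra}\int_\Pi e^{\la\zeta,X\ra}r_{j\kappa}\,n(\cdot-j\mu)\,dt^\kappa_{f,g}.$$
By \eqref{var}, \eqref{direction}, \eqref{nbound} and $|\kappa|\le j|\mu|$, each term is at most
$$C\|f\|\|g\|\,e^{j|\mu|(R+R'-(1-\varepsilon)|X|)}.$$
Since $j|\mu|\ge\delta$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{restr}]
The case $d=0$ is trivial. Since $\cU$ is finite, we may fix $U$ with $d\ge1$. Normalize $\|f\|=\|g\|=1$, and identify $\Pi$ with $U$ by $\zeta=\Lambda+i\lambda$.

Apply Proposition \ref{huygens} with $\varepsilon=1/2$ and $R'=R$. By Fourier inversion, the measure $n\,t_{f,g}$ on $\Pi$ has a density $F$ that is holomorphic and bounded by $Ce^{2\delta R}$ for $|\operatorname{Im}\lambda|<\delta/4$. The factors $\la\alpha_i,\zeta\ra+\gamma_i$ have no zeros on $\Pi^\circ$. By varying $\mathcal L$, we see that $t_{f,g}$ has an analytic density $\tau$ on $U^\circ$, and $\int|\tau|\le1$. From now on $\mathcal L$ is fixed.

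\emph{Removing the factor $n$.} There are $\eta,c>0$, independent of $\Lambda$ and $\lambda_0$, with $\eta<\delta/4$, such that
\begin{equation}\label{lower}
|n(\Lambda+i\lambda)|\ge c\prod_l\min(1,|l(\lambda)|)\qquad(\lambda\in U_\C,\ |\lambda-\lambda_0|<\eta).
\end{equation}
Here $l$ runs over the forms $\ell\in\mathcal L$ and $\la\alpha_i,\cdot\ra$. For the sine factors, use $\sin2\pi\ell(\Lambda+i\lambda)=i\sinh2\pi\ell(\lambda)$. The other factors have numerators $b+i\la\alpha_i,\lambda\ra$, where $b=\la\alpha_i,\Lambda\ra+\gamma_i$ lies in a fixed arithmetic progression. Thus either $b=0$ or $|b|$ is bounded below, and \eqref{lower} follows in both cases.

On the ball in \eqref{lower}, $F/n$ can have poles only along the hyperplanes $l=0$. A pole along one of them would have nonzero leading coefficient at some real point lying on no other. This would contradict the integrability of $\tau=F/n$ on the real points. So $F/n$ is holomorphic on the ball.

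Fix a unit vector $e\in U$ with all $l(e)\ne0$. If $|\lambda-\lambda_0|<\eta/2$, each function $z\mapsto l(\lambda+ze)$ has exactly one zero. Hence there is a circle $|z|=s<\eta/2$ on which all of them are bounded below by a uniform constant. The maximum principle gives $|F/n|\le Ce^{2\delta R}$ at $\lambda$. As $\lambda_0\in U$ is arbitrary, $\tau$ extends holomorphically to $|\operatorname{Im}\lambda|<\eta/2$, with the bound $Ce^{2\delta R}$.

\emph{The bound $R^d$.} Consider the Fourier transform of $e^{-|\lambda-\lambda_0|^2}\tau(\lambda)$. It is at most $1$, since $\int|\tau|\le1$. A shift of contour shows that it is also at most $Ce^{2\delta R-\eta|X|/4}$. Therefore
$$|\tau(\lambda_0)|\le C\int_U\min\bigl(1,e^{2\delta R-\eta|X|/4}\bigr)\,dX\le CR^d.\qedhere$$
\end{proof}

\section{Eigenspaces and Poisson transforms on $G/H$}

For $\zeta\in S$, let $\cE_\zeta$ be the space of $u\in L^2_{\rm loc}(Z)$ that satisfy $D_pu=p(\zeta)u$, as distributions, for all invariant $p$. Put
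$$M_{\zeta,R}(u)=\frac1{c_{d(\zeta)}R^{d(\zeta)}}\int_{B(R)}|u|^2\,dx,\qquad
\cE^2_\zeta=\Bigl\{u\in\cE_\zeta:\liminf_{R\to\infty}M_{\zeta,R}(u)<\infty\Bigr\}.$$

By Theorem \ref{restr}, there is an operator $T(\zeta):L^2_c\to L^2_{\rm loc}(Z)$ defined by
$$(T(\zeta)f,g)=|W\zeta|\,\tau_{f,g}(\zeta).$$
It depends only on $W\zeta$, and
\begin{equation}\label{disint}
(E(\Omega)f,g)=\int_\Omega(T(\zeta)f,g)\,d\zeta\qquad(\Omega\subset S/W).
\end{equation}
The densities are continuous on each stratum. Hence for \emph{every} $\zeta\in S$, the operator $T(\zeta)$ is positive, commutes with $G$, and takes values in $\cE_\zeta$.

Let $\cH_\zeta$ be the space of $u\in L^2_{\rm loc}(Z)$ such that, for some $M$,
\begin{equation}\label{rkhs}
|(u,g)|^2\le M\,(T(\zeta)g,g)\qquad\text{for all }g\in L_c^2,
\end{equation}
and let $\|u\|_\zeta^2$ be the least such $M$. By Theorem \ref{restr}, it suffices to test \eqref{rkhs} on $K$-finite $g\in C_c^\infty(Z)$. The same theorem gives the uniform estimate
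\begin{equation}\label{unif}
\sup_{R\ge1}M_{\zeta,R}(u)\le C\|u\|^2_\zeta .
\end{equation}
By the Riesz representation theorem, $\cH_\zeta$ is a Hilbert space in which $T(\zeta)L^2_c$ is dense, and $(u,T(\zeta)g)_\zeta=(u,g)$. In particular $\cH_\zeta\subset\cE^2_\zeta$, and translations define a continuous unitary representation of $G$ on $\cH_\zeta$.

Call a family $(u_\zeta)$ measurable if $\zeta\mapsto(u_\zeta,g)$ is measurable for each $g\in L^2_c$. By \eqref{disint}, the map $f\mapsto(T(\zeta)f)_\zeta$ extends to an isometry
$$\cQ:L^2(Z)\longrightarrow\int^\oplus_{S/W}\cH_\zeta\,d\zeta .$$
Its components $\cQ_\zeta f$ are the \emph{generalized spectral projections}. They are determined for almost every $\zeta$ by
\begin{equation}\label{defQ}
(E(\Omega)f,g)=\int_\Omega(\cQ_\zeta f,g)\,d\zeta\qquad(g\in L^2_c,\ \Omega\subset S/W).
\end{equation}

Now let $(\pi,\cH_\pi)$ be an irreducible unitary representation of $G$, and $\eta\ne0$ an $H$-fixed distribution vector. The Fourier transform of $\phi\in C_c^\infty(Z)$ is the smooth vector $\cF\phi=\int_Z\phi(x)\pi(x)\eta\,dx$. The \emph{Poisson transform} $\cP=\cP_{\pi,\eta}$ is its adjoint: $(\cP v,\phi)=(v,\cF\phi)$ for any distribution vector $v$. It is equivariant and injective on $\cH_\pi$. For smooth $v$, it is given by $\cP v(gH)=(v,\pi(g)\eta)$.

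We say that $(\pi,\eta)$ \emph{belongs to} $\zeta\in S$ if $\cP v\in\cE^2_\zeta$ for at least one nonzero $v\in\cH_\pi$. Almost every pair in the Plancherel formula of \cite{De2,BS} belongs to its spectral parameter. Indeed, comparing that formula with \eqref{disint}, on a countable dense set of $\phi$, bounds $\|\cF\phi\|^2$ by a multiple of $(T(\zeta)\phi,\phi)$ almost everywhere. Then $\cP\cH_\pi\subset\cH_\zeta$ by \eqref{rkhs}.

\section{Announcement of the main theorems}

For a measurable family $u=(u_\zeta)$ with $u_\zeta\in\cE_\zeta$, put
$$N_R(u)^2=\int_{S/W}M_{\zeta,R}(u_\zeta)\,d\zeta,\qquad\|u\|_+=\sup_{R\ge1}N_R(u).$$
Let $\cE^2_+$ be the space of such families with $\|u\|_+<\infty$, modulo equality almost everywhere.

\begin{theorem}[Strichartz's conjecture for spectral projections on $G/H$]\label{mainQ}
\ 

$(1)$ There is a constant $C$ such that, for every $f\in L^2(Z)$,
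$$\|f\|\le\|\cQ f\|_+\le C\|f\|,\qquad\lim_{R\to\infty}N_R(\cQ f)=\|f\|.$$

$(2)$ The map $\cQ$ is a topological isomorphism from $L^2(Z)$ onto $\cE^2_+$. More precisely, every measurable family $u_\zeta\in\cE_\zeta$ with $\liminf_{R\to\infty}N_R(u)<\infty$ equals $\cQ f$ for a unique $f\in L^2(Z)$.
\end{theorem}

This will follow from the next theorem, which holds at every point of $S$.

\begin{theorem}[Strichartz's conjecture for Poisson transforms on $G/H$]\label{mainP}
Let $\zeta\in S$.

$(1)$ We have $\cE^2_\zeta=\cH_\zeta$. Every $u$ in this space satisfies
$$\lim_{R\to\infty}M_{\zeta,R}(u)=\|u\|_\zeta^2,\qquad\sup_{R\ge1}M_{\zeta,R}(u)\le C\|u\|^2_\zeta,$$
with $C$ independent of $\zeta$ and $u$.

$(2)$ If $(\pi,\eta)$ belongs to $\zeta$, there is $a=a(\pi,\eta)>0$ such that $\cP v\in\cE_\zeta^2$ and
$$\lim_{R\to\infty}M_{\zeta,R}(\cP v)=a\|v\|^2\qquad\text{for all }v\in\cH_\pi .$$
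A distribution vector $v$ lies in $\cH_\pi$ if and only if $\cP v\in\cE^2_\zeta$.

$(3)$ The space $\cE_\zeta^2$ is an orthogonal sum of finitely many ranges $\cP_{\pi,\eta}\cH_\pi$. The sum may be empty.
\end{theorem}

\begin{theorem}[Inversion formula]\label{inv}
Let $(\pi,\eta)$ belong to $\zeta$, and put $d=d(\zeta)$. Then $\cF$ extends continuously to $L^2_c$, and every $v\in\cH_\pi$ is recovered from $u=\cP v$ by
$$v=\lim_{R\to\infty}\frac1{a\,c_dR^d}\,\cF\bigl(1_{B(R)}u\bigr)\quad\text{in }\cH_\pi .$$
\end{theorem}

\begin{remark}\label{special}
For $H=K$ and regular $\lambda$, the operator $T(i\lambda)$ is a constant multiple of $|\mathbf c(\lambda)|^{-2}\cP_\lambda\cP_\lambda^*$, where $\cP_\lambda$ is the classical Poisson transform. We recover the theorems of \cite{Ka}. We do not treat the faster growth at singular $\lambda$ studied in \cite{Ka2}.

Next take $Z=G_1=(G_1\times G_1)/\operatorname{diag}G_1$. Then $\mathbb D(Z)$ is the centre of the enveloping algebra. After a rescaling of the metric, which leaves \eqref{intro} unchanged, the $B(R)$ are the preimages of the balls of $G_1/K_1$. If $F$ is a finite-dimensional unitary $K_1$-module, the $L^2$ sections of $G_1\times_{K_1}F$ are the $K_1$-invariants in $L^2(G_1)\otimes F$. So Theorem \ref{mainQ} applies to every homogeneous vector bundle, with a constant independent of the bundle. For $G_1=\mathrm{SO}_0(n,1)$ and $F=\bigwedge^p\C^n$, it gives the theorem of \cite{BK1} on spectral projections, with the supremum taken over $R\ge1$.
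\end{remark}

\section{A mean value formula for joint eigenfunctions}

For $K$-finite $f,g\in C_c^\infty(Z)$, put
$$\Phi_{f,g}(X)=\int e^{\la\zeta,X\ra}\,dt_{f,g}(\zeta)\qquad(X\in V).$$
The measure $t_{f,g}$ lies in a strip and has all moments, so $\Phi_{f,g}$ is smooth and $W$-invariant. For invariant $p$ we have $p(\partial)\Phi_{f,g}=\Phi_{D_pf,g}$.

The next lemma is a form of the support estimate in Arthur's multiplier theorem \cite{Ar}, which is known on $G/H$ \cite{BFS}. We include a short proof by spherical means, in the spirit of \'Asgeirsson's mean value theorem.

\begin{lemma}\label{speed}
If $g$ is supported in $B(R)$ and $f$ vanishes on $B(R+r)$, then $\Phi_{f,g}(X)=0$ for $|X|<r$.
\end{lemma}

\begin{proof}
Let $\Delta=\sum Y_j^2$, for an orthonormal basis $(Y_j)$ of $\mathfrak g$, act on $Z$. It is elliptic, and by \eqref{lip} the function $|x|$ is $1$-Lipschitz for the associated Riemannian metric. On each $K$-isotypic subspace, $\Box$ differs from $\Delta$ by a constant. Finite propagation speed for the Klein--Gordon equation, applied to $D_{p^\natural}f$, gives
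\begin{equation}\label{wave}
\int p(\zeta)\cosh\bigl(s\sqrt{\la\zeta,\zeta\ra}\bigr)\,dt_{f,g}=0\qquad(|s|<r)
\end{equation}
for every polynomial $p$.

Let $\psi$ be a radial test function on the ball $|X|<r$. Its Laplace transform is $\int\psi_1(s)\cosh(s\sqrt{\la\zeta,\zeta\ra})\,ds$, where $\psi_1(s)$ is the integral of $\psi$ over a hyperplane at distance $|s|$ from $0$. By \eqref{wave}, $\Phi_{f,g}$ is orthogonal to all derivatives of $\psi$. If $p$ is harmonic and homogeneous of degree $k$, then
$$p(\partial)\bigl[h(|X|^2)\bigr]=2^kp(X)\,h^{(k)}(|X|^2).$$
Thus these derivatives span a dense subspace of $L^2$ of the ball, and the lemma follows.
\end{proof}

\begin{proposition}\label{mean}
Let $u\in\cE_{\zeta_0}$ and $\phi\in C_c^\infty(B(R))$ be $K$-finite. Let $\chi\in C_c^\infty(Z)$ be $K$-invariant and equal to $1$ on $B(R+r)$. If $m(\zeta)=\int_V\psi(X)e^{\la\zeta,X\ra}dX$ for a test function $\psi$ on the ball $|X|<r$, then
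$$m^\natural(\zeta_0)\,(u,\phi)=\int m\,dt_{\chi u,\phi}.$$
\end{proposition}

\begin{proof}
The function $u$ is smooth, by ellipticity of $\Delta$. Put $\Phi=\Phi_{\chi u,\phi}$. For invariant $p$, Lemma \ref{speed} applied to $(D_p-p(\zeta_0))(\chi u)$ shows that $p(\partial)\Phi=p(\zeta_0)\Phi$ on $|X|<r$. In particular, $\Phi$ is analytic there. Since $\Phi$ is $W$-invariant, every polynomial $p$ satisfies
$$p(\partial)\Phi(0)=p^\natural(\partial)\Phi(0)=p^\natural(\zeta_0)\,(u,\phi).$$
Hence $\Phi(X)=(u,\phi)\,(e^{\la\cdot,X\ra})^\natural(\zeta_0)$ for $|X|<r$. Now integrate against $\psi$.
\end{proof}

\section{Proof of Theorem \ref{mainP} -- the range of the Poisson transforms}

Denote the parameter by $\zeta_0=\Lambda+i\lambda_0\in\Pi^\circ$, where $\Pi=\Lambda+iU$. Put $d=\dim U$, $w=|W\zeta_0|$, $T=T(\zeta_0)$ and $M_R=M_{\zeta_0,R}$. Let $\Omega$ be a neighbourhood of $\zeta_0$ as in \eqref{CS}.

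\medskip\noindent\textbf{Proof of item (1).} In view of \eqref{unif}, it suffices to prove two assertions:
\begin{itemize}
\item[(a)] If $u\in\cH_{\zeta_0}$, then $\limsup M_R(u)\le\|u\|^2_{\zeta_0}$.
\item[(b)] If $u\in\cE^2_{\zeta_0}$, then $u\in\cH_{\zeta_0}$ and $\|u\|_{\zeta_0}^2\le\liminf M_R(u)$.
\end{itemize}
When $d=0$, the operator $T$ is the orthogonal projection onto $\cE_{\zeta_0}\cap L^2(Z)$, and both are clear. Assume $d\ge1$.

\smallskip\emph{Proof of} (a). By \eqref{unif} and density, we may take $u=Tf$ with $f\in L^2(B(R_0))$. Let $0<\varepsilon<1/2$, and apply Proposition \ref{huygens} with $\mathcal L$ chosen so that $n(\zeta_0)\ne0$. Put
$$r=\frac{R+R_0}{1-2\varepsilon},\qquad k_r(\lambda)=(2\pi)^{-d}\int_{X\in U,\ |X|<r}e^{i\la\lambda-\lambda_0,X\ra}\,dX .$$
Let $g\in L^2(B(R))$ have norm one. In the Fourier inversion formula for $n\tau_{f,g}$ at $\lambda_0$, the integrand is $O(e^{-\delta\varepsilon|X|})$ for $|X|\ge r$. Hence, uniformly in $g$,
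$$n(\zeta_0)\tau_{f,g}(\zeta_0)=\int_{\Pi^\circ}k_r\,n\,dt_{f,g}+o(1)\qquad(R\to\infty).$$
By the Euclidean Plancherel theorem, $|k_r|^2/(c_dr^d)$ is an approximate identity at $\lambda_0$. The function $|n|^2\tau_{f,f}$ is bounded, and continuous at $\zeta_0$. So \eqref{CS} gives
$$|(Tf,g)|=w|\tau_{f,g}(\zeta_0)|\le(c_dr^d)^{1/2}\bigl((w\,\tau_{f,f}(\zeta_0))^{1/2}+o(1)\bigr).$$
Here $w\,\tau_{f,f}(\zeta_0)=\|u\|^2_{\zeta_0}$. Take the supremum over $g$, let $R\to\infty$, and then let $\varepsilon\to0$.

\smallskip\emph{Proof of} (b). Let $M=\liminf M_R(u)$, and fix a $K$-finite $\phi\in C_c^\infty(Z)$. We must show that $|(u,\phi)|^2\le M(T\phi,\phi)$. Projecting $u$ onto the $K$-types of $\phi$ does not increase $M_R(u)$, so we may assume that $u$ is $K$-finite.

The measure $t_{\phi,\phi}$ is carried by finitely many strata $\Pi'^\circ$, where $\Pi'=\Lambda'+iU'$, and it has bounded density on each. Choose a polynomial $p$ with $p(\zeta_0)=1$ that vanishes at the other points of $W\zeta_0$, and on each of these $\Pi'$ for which $\zeta_0\notin\Lambda'+U'_\C$.

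Each remaining $\Pi'\ne\Pi$ satisfies $U\subsetneq U'$ and $\Lambda-\Lambda'\in U'$. Given $\varepsilon>0$, there is a function $b$, the Laplace transform of a test function on $U^\perp$, such that $b(\zeta_0)=1$ and
\begin{equation}\label{small}
\int_{U'\cap U^\perp}|(pb)(\Lambda'+i\lambda_0+i\xi)|^2\,d\xi<\varepsilon
\end{equation}
for all these $\Pi'$. Indeed, by \eqref{peak}, $\Theta_N$ satisfies \eqref{small} for large $N$. It is the Laplace transform of a Gaussian on $U^\perp$. We cut that Gaussian off smoothly far from the origin, and renormalize.

Let $\psi$ be a test function on the unit ball of $U$ with integral one. Put $J=(2\pi)^d\int|\psi|^2$ and
$$m_r(\zeta)=p(\zeta)\,b(\zeta)\int_U\psi(X)e^{r\la\zeta-i\lambda_0,X\ra}\,dX .$$
Then $m_r^\natural(\zeta_0)=1/w$, and $m_r$ is the Laplace transform of a test function on a ball of radius $r+O(1)$ in $V$. On $\Pi$ and on the remaining planes, the squared modulus of the last integral is $Jr^{-d}$ times an approximate identity at $\lambda_0$ in the variable $\lambda_U$. Using \eqref{small}, we get
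$$\lim_{r\to\infty}r^d\int_\Omega|m_r|^2\,dt_{\phi,\phi}=J\tau_{\phi,\phi}(\zeta_0),\qquad
\limsup_{r\to\infty}r^d\int_{S\setminus\Omega}|m_r|^2\,dt_{\phi,\phi}\le C_\phi J\varepsilon .$$

Apply Proposition \ref{mean} to $m_r$, with $0\le\chi\le1$ supported in $B(r+r_0)$ for a suitable fixed $r_0$. By \eqref{CS},
$$\frac{|(u,\phi)|}{w}\le\|u\|_{L^2(B(r+r_0))}\Bigl(w^{-1/2}\|m_r\|_{L^2(\Omega,t_{\phi,\phi})}+\|m_r\|_{L^2(S\setminus\Omega,t_{\phi,\phi})}\Bigr).$$
Let $r+r_0\to\infty$ along a sequence realizing the lower limit, and then let $\varepsilon\to0$. This gives
$$|(u,\phi)|^2\le c_dJM\,w\,\tau_{\phi,\phi}(\zeta_0)=c_dJM\,(T\phi,\phi).$$
As $\psi$ approaches the normalized indicator function of the unit ball, $J$ tends to $1/c_d$. This proves (b).

\medskip\noindent\textbf{Proof of item (2).} The graph
$$\{(v,\cP v):v\in\cH_\pi,\ \cP v\in\cH_{\zeta_0}\}\subset\cH_\pi\oplus\cH_{\zeta_0}$$
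is closed, $G$-invariant and nonzero. Its projection to $\cH_\pi$ is an injective intertwining operator. By polar decomposition and Schur's lemma, this projection is a multiple of a unitary operator onto $\cH_\pi$. Hence $\cP\cH_\pi\subset\cH_{\zeta_0}$ and $\|\cP v\|^2_{\zeta_0}=a\|v\|^2$, where $a>0$ because $\cP$ is injective. The limit formula follows from item (1).

If $v$ is a distribution vector with $\cP v\in\cE^2_{\zeta_0}$, its $K$-isotypic components $v_j$ lie in $\cH_\pi$ and satisfy $a\sum_j\|v_j\|^2=\|\cP v\|_{\zeta_0}^2<\infty$. So $v\in\cH_\pi$.

\medskip\noindent\textbf{Proof of item (3).} The unitary representation $\cH_{\zeta_0}$ has an infinitesimal character. Only finitely many irreducible representations have this character, so $\cH_{\zeta_0}$ is a discrete sum of them. On each irreducible summand, evaluation of smooth vectors at $eH$ defines an $H$-fixed distribution vector $\eta$, and the inclusion into functions on $Z$ is $\cP_{\pi,\eta}$. The sum is finite because the space of $H$-fixed distribution vectors of $\pi$ is finite-dimensional \cite{vdB}.\qed

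\section{Proof of Theorem \ref{inv} -- the inversion formula}

By Theorem \ref{mainP}, $\cP$ is bounded from $\cH_\pi$ to $L^2(B(R))$, and its adjoint extends $\cF$. Put
$$A_R=(a\,c_dR^d)^{-1}\cF\,1_{B(R)}\,\cP\qquad(R\ge1).$$
Then $(A_Rv,v)=a^{-1}M_{\zeta,R}(\cP v)$. So the operators $A_R$ are uniformly bounded and tend weakly to the identity. They commute with $K$, and the $K$-isotypic subspaces of $\cH_\pi$ are finite-dimensional. Therefore $A_Rv\to v$ in norm for $K$-finite $v$, and hence for all $v$.\qed

\section{Proof of Theorem \ref{mainQ} -- the range of the spectral projections}

\noindent\textbf{Proof of item (1).} We have $\int\|\cQ_\zeta f\|_\zeta^2\,d\zeta=\|f\|^2$. By Theorem \ref{mainP}, $M_{\zeta,R}(\cQ_\zeta f)$ tends to $\|\cQ_\zeta f\|^2_\zeta$ and is bounded by $C\|\cQ_\zeta f\|_\zeta^2$, with $C$ independent of $\zeta$. Integrating gives the upper bound. Dominated convergence gives the limit, and with it the lower bound.

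\medskip\noindent\textbf{Proof of item (2).} Suppose $\liminf N_R(u)<\infty$. By Fatou's lemma, $u_\zeta\in\cE_\zeta^2$ for almost every $\zeta$. By Theorem \ref{mainP} and Fatou's lemma again, $u$ belongs to $\int^\oplus\cH_\zeta\,d\zeta$. It remains to show that the isometry $\cQ$ is onto this space.

By \eqref{defQ}, $\cQ E(\Omega)g=1_\Omega\cQ g$. If a family $v$ is orthogonal to the range of $\cQ$, then
$$\int_\Omega(v_\zeta,g)\,d\zeta=\int_\Omega(v_\zeta,T(\zeta)g)_\zeta\,d\zeta=0$$
for all Borel sets $\Omega$ and all $g\in L^2_c$. Letting $g$ run over a countable dense subset of each $L^2(B(R))$, $R\in\mathbb N$, we conclude that $v_\zeta=0$ almost everywhere.\qed

\section{Appendix}

We prove Lemmas \ref{pieri} and \ref{key}. The action of the affine Weyl group used here is due to Cherednik \cite{Ch}. We verify the relations we need directly, so that nonreduced root systems are included.

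\subsection{The affine Weyl group}
For $\xi\in V$, the Cherednik operator on $\C[Q]$ is
$$\sD_\xi=\partial_\xi+\sum_{\alpha>0}k_\alpha\la\alpha,\xi\ra\frac1{1-e^{-\alpha}}(1-s_\alpha)-\la\rho,\xi\ra .$$
These operators commute, so $p(\sD)$ is defined for every polynomial $p$ on $V_\C$. If $p$ is $W$-invariant, then $p(\sD)\varphi_\kappa=p(\kappa+\rho)\varphi_\kappa$; see \cite{Op,HS}.

The group $\widetilde W=Q\rtimes W$ acts on $V_\C$ by affine maps, and on $\C[Q]$ by $e^\nu\mapsto e^{v(\nu)}$. It is a Coxeter group. Its simple reflections $s_i$ are the reflections in the walls of the alcove $\mathbf A=\{\chi_i>0\text{ for all }i\}$. We list them, together with constants $k_i$; here $k_{2\beta}=0$ if $2\beta\notin\Sigma$.
\begin{itemize}
\item For a simple root $\beta$: $\ s_i=s_\beta$, $\ \chi_i=\la\cdot,\beta^\vee\ra$, $\ k_i=k_\beta+2k_{2\beta}$.
\item For the shortest dominant root $\beta$ of an irreducible component: $\ s_i(\zeta)=s_\beta\zeta+\beta$, $\ \chi_i=1-\la\cdot,\beta^\vee\ra$, $\ k_i=k_\beta$.
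\end{itemize}
We claim that
\begin{equation}\label{hecke}
p(\sD)\,s_i=s_i\,(p\circ s_i)(\sD)-k_i\Bigl(\frac{p-p\circ s_i}{\chi_i}\Bigr)(\sD).
\end{equation}
By the Leibniz rule for divided differences, it suffices to treat $p=\la\cdot,\xi\ra$. The operator $\sD_\xi+\frac12\sum_{\alpha>0}k_\alpha\la\alpha,\xi\ra s_\alpha$ does not depend on the positive system. Hence, for any root $\beta$,
\begin{equation}\label{conj}
s_\beta\sD_{s_\beta\xi}s_\beta=\sD_\xi+\sum_{\alpha>0,\ s_\beta\alpha<0}k_\alpha\la\alpha,\xi\ra s_\alpha .
\end{equation}
For simple $\beta$, this is \eqref{hecke}. For shortest dominant $\beta$, we have $\la\beta,\alpha^\vee\ra\in\{0,1\}$ for all positive $\alpha\ne\beta$. So the sum in \eqref{conj} runs over the $\alpha>0$ with $\la\alpha,\beta\ra>0$. The definition of $\sD_\xi$ gives
\begin{align*}
\sD_\xi e^\beta&=e^\beta\Bigl(\sD_\xi+\la\beta,\xi\ra+\sum_{\alpha>0,\ \la\alpha,\beta\ra>0}k_\alpha\la\alpha,\xi\ra s_\alpha\Bigr)+k_\beta\la\beta,\xi\ra s_\beta\\
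&=e^\beta\bigl(s_\beta\sD_{s_\beta\xi}s_\beta+\la\beta,\xi\ra\bigr)+k_\beta\la\beta,\xi\ra s_\beta .
\end{align*}
Multiplying on the right by $s_\beta$ yields \eqref{hecke} for $s_i=e^\beta s_\beta$.

Define operators on meromorphic functions on $V_\C$ by
\begin{equation}\label{hat}
\widehat{s_i}\,m=m\circ s_i-k_i\,\frac{m-m\circ s_i}{\chi_i}.
\end{equation}
Let $\ev:\C[Q]\to\C$ be the $\widetilde W$-invariant functional $e^\nu\mapsto1$. The map $p\mapsto\ev\circ p(\sD)$ is injective. Indeed, its kernel is an ideal, and a nonzero ideal contains a nonzero invariant polynomial $p$. But then $\ev(p(\sD)\varphi_\nu)=p(\nu+\rho)$ cannot vanish for all $\nu\in Q^+$.

It now follows from \eqref{hecke} that $s_i\mapsto\widehat{s_i}$ extends to an anti-homomorphism $v\mapsto\widehat v$ of $\C[\widetilde W]$ into operators on polynomials, with
\begin{equation}\label{dual}
\ev\circ p(\sD)\circ v=\ev\circ(\widehat vp)(\sD).
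\end{equation}
The relations remain valid on meromorphic functions, because a finite sum $m\mapsto\sum_vr_v\cdot(m\circ v)$ with rational coefficients is determined by its action on polynomials.

\subsection{Proof of Lemma \ref{pieri}}
Regard $\varphi_\kappa\in\C[Q]^W$ as a central element of $\C[\widetilde W]$, and put $L_\kappa=\widehat{\varphi_\kappa}$. By \eqref{hat}, a function is $W$-invariant exactly when it is fixed by the $\widehat{s_i}$ with $s_i\in W$. Hence $L_\kappa$ preserves $W$-invariance.

Each $\widehat{s_i}$ preserves polynomials and entire functions. By Cauchy's estimate, $|\widehat{s_i}m(\zeta)|$ is bounded by a constant times the supremum of $|m|$ on the unit balls around $\zeta$ and $s_i\zeta$. Iterating gives \eqref{Lbound} for invariant $m$.

By \eqref{sep}, the right side of \eqref{Lpoly} is an invariant differential operator applied to $f$, say $D_{p'}f$. Take $f=\varphi_\nu$ and evaluate at $eH$. The product $\varphi_\kappa\varphi_\nu$ is a linear combination of spherical polynomials, on which $D_p$ and $p(\sD)$ agree. So \eqref{dual} gives
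$$p'(\nu+\rho)=D_p(\varphi_\kappa\varphi_\nu)(eH)=\ev\bigl(p(\sD)(\varphi_\kappa\varphi_\nu)\bigr)=(L_\kappa p)(\nu+\rho).$$
This holds for all $\nu\in Q^+$, so $p'=L_\kappa p$.\qed

\subsection{Proof of Lemma \ref{key}}
Let $P=\conv(W\mu)$, and let $W_\mu$ be the stabilizer of $\mu$ in $W$.

\smallskip\emph{Step 1.} Suppose that $y\in\widetilde W$, and that no wall separating $\mathbf A$ from $y\mathbf A$ belongs to a root orthogonal to $\mu$. We claim that
\begin{equation}\label{expand}
m\circ y=\sum_{v\le y}\widehat v\,(r_vm),\qquad r_v\in\cO_\mu,
\end{equation}
where $\le$ is the Bruhat order and the $r_v$ do not depend on $m$.

Put $e_i=k_i/(\chi_i-k_i)$. By \eqref{hat}, $m\circ s_i=\widehat{s_i}((1+e_i)m)+e_im$. Write $y=y's_i$ with $y'$ shorter than $y$. The function $\chi_i\circ y'^{-1}$ vanishes on a wall separating $\mathbf A$ from $y\mathbf A$. Hence $e=e_i\circ y'^{-1}$ lies in $\cO_\mu$, and
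$$m\circ y=\widehat{s_i}\bigl[((1+e)m)\circ y'\bigr]+(em)\circ y'.$$
The hypothesis on $y$ passes to $y'$, and $\widehat{s_i}\,\widehat v=\widehat{vs_i}$. So \eqref{expand} follows by induction on the length.

Moreover, $v\le y$ implies $v(0)\in\conv(Wy(0))$. It suffices to check this for $v=sy$, where $s$ is the reflection in a wall $\la\cdot,\alpha^\vee\ra=c$ separating $\mathbf A$ from $y\mathbf A$. In that case $c$ lies between $0$ and $\la y(0),\alpha^\vee\ra$. So $sy(0)$ lies on the segment from $y(0)$ to $s_\alpha y(0)$.

\smallskip\emph{Step 2.} In each coset $W_\mu x$ of $W$, choose the representative $x$ such that $x^{-1}\alpha>0$ for all positive $\alpha\perp\mu$. For $j\ge0$, define
$$(Y_jm)(\zeta)=\frac{|W_\mu|}{|W|}\sum_xm(x\zeta+j\mu).$$
If $m$ is $W_\mu$-invariant, then
\begin{equation}\label{Yj}
Y_jm=\bigl(m(\cdot+j\mu)\bigr)^\natural .
\end{equation}
For indivisible positive $\alpha\perp\mu$, the function $\la\cdot,\alpha^\vee\ra$ takes values in $(0,1)$ on both $\mathbf A$ and $x\mathbf A+j\mu$. So Step 1 applies to each map $\zeta\mapsto x\zeta+j\mu$.

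Let $\mathcal M_j\subset\C[\widetilde W]$ be the span of those $v$ with $v(0)\in jP$, and let $v\otimes r\in\mathcal M_j\otimes\cO_\mu$ act by $m\mapsto\widehat v(rm)$. We have shown that $Y_j$ is represented by an element $y_j\in\mathcal M_j\otimes\cO_\mu$.

\smallskip\emph{Step 3.} By Gordan's lemma, the graded algebra $\bigoplus_{j\ge0}\C[Q\cap jP]$ is finitely generated. By Noether's theorem, its subalgebra of invariants
$$\mathcal R=\bigoplus_{j\ge0}\C[Q\cap jP]^W$$
is finitely generated, and the full algebra is a finite $\mathcal R$-module. The module $\mathcal M=\bigoplus_j\mathcal M_j$ is a sum of $|W|$ copies of the full algebra, so it too is finite over $\mathcal R$. The part of $\mathcal R$ of degree $j$ has the basis $\varphi_\kappa$, $\kappa\in Q^+\cap jP$.

Let $\mathcal B$ be the algebra generated by the finitely many functions $\la\alpha,\cdot\ra^{-1}$ with $\la\alpha,\mu\ra\ne0$. Then $\cO_\mu$ is the localization of $\mathcal B$ at the elements $1+\gamma\la\alpha,\cdot\ra^{-1}$. Equivalently, it is the localization at the products of these elements over $W_\mu$-orbits. Let $\cO'$ be the corresponding localization of $\mathcal B^{W_\mu}$. Then $\cO'$ is Noetherian, its elements are $W_\mu$-invariant, and $\cO_\mu$ is finite over $\cO'$.

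Thus $\mathcal M\otimes\cO_\mu$ is a finite module over the commutative Noetherian ring $\mathcal R\otimes\cO'$. The chain of submodules generated by $y_0,\dots,y_j$ must stabilize. So for some $N\ge1$, the element $y_N$ lies in the submodule generated by $y_0,\dots,y_{N-1}$. Take the component of degree $N$, and recall that the $\varphi_\kappa$ are central. We obtain
$$Y_Nm=\sum_{j=1}^N\ \sum_{\kappa\in Q^+\cap jP}L_\kappa Y_{N-j}(r'_{j\kappa}m),\qquad r'_{j\kappa}\in\cO'.$$

For $W_\mu$-invariant $m$, apply this identity to $m(\cdot-N\mu)$ and use \eqref{Yj}. The result is the formula of the lemma, with $r_{j\kappa}=r'_{j\kappa}(\cdot+(N-j)\mu)\in\cO_\mu$. These coefficients are $W_\mu$-invariant. Hence neither side of the formula changes when $m$ is averaged over $W_\mu$, and it holds for all $m$. Finally, $\kappa\in jP$ implies $|\kappa|\le j|\mu|$.\qed

\end{document}
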